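\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=20mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{ass}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\md}{\mathrm d}
\newcommand{\mf}{\mathfrak}
\newcommand{\ml}{\mathcal}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fy}{\mathfrak y}
\newcommand{\fw}{\mathfrak w}
\newcommand{\un}{u^{(\nu)}}
\newcommand{\uz}{u^{(0)}}
\newcommand{\ua}{u^{\mathrm{app}}}
\newcommand{\ha}{h^{\mathrm{app}}}
\newcommand{\tin}{t_{\mathrm{in}}}
\newcommand{\Oin}{O_{\mathrm{in}}}
\newcommand{\be}{\bar\varepsilon}
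\newcommand{\se}{\mathsf e}
\newcommand{\sn}{\mathsf n}
\newcommand{\sC}{\mathsf C}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sech}{sech}

\title{The Inviscid Limit for Systems of Conservation Laws\\ through Shock Formation and Development}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a strictly hyperbolic system of $n$ conservation laws in one space dimension, with viscosity $\nu\pa_x^2u$ and with smooth data that form a nondegenerate shock at $t=0$. Pointwise estimates for the inviscid limit were proved for systems up to $t=0$ by Anderson, Chaturvedi and Graham, and for the Burgers equation past $t=0$ by Wang, Yang and Zhang. We prove such estimates for systems up to a positive time independent of $\nu$. The data need not be small, and the shock may belong to any family. We also identify the leading term of the error. As a result, the term $\nu^{1/4}$ in the bound of Wang, Yang and Zhang is replaced by one that is smaller outside the formation region, and the local $L^1$ error is determined up to $O(\nu)$. The proof uses a low-order approximate solution and a weighted $L^q$ estimate, with $q<2$, for the flux of the error.
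\end{abstract}

\tableofcontents

\section{Introduction}
This paper concerns the viscous system
\begin{equation}\label{eq:visc}
\left\{\begin{aligned}
&\pa_t\un+\pa_xf(\un)=\nu\pa_x^2\un,\\
&\un(\tin,x)=u_0(x),
\end{aligned}\right.
\end{equation}
where $\un\in\R^n$, $n\ge1$, $\tin<0$, and $u_0$ is smooth and independent of $\nu$. The inviscid solution $\uz$ with these data is assumed to lose smoothness first at $(t,x)=(0,0)$, in a nondegenerate way. A shock of strength about $\sqrt t$ then issues from that point. We describe $\un-\uz$ pointwise on a fixed time interval that contains $t=0$ in its interior.

\subsection{Background}
For data of small total variation, Bianchini and Bressan \cite{BB} proved that the solutions of \eqref{eq:visc} converge as $\nu\to0$. Bressan and Yang \cite{BY} obtained the $L^1$ rate $\sqrt\nu\,|\log\nu|$ for genuinely nonlinear systems. For piecewise smooth solutions of scalar convex laws the $L^1$ rate is $\nu|\log\nu|$, by Tang and Teng \cite{TT}, and Wang \cite{W} showed that shock formation does produce the logarithm. Pointwise descriptions for systems were given by Goodman and Xin \cite{GX}, Yu \cite{Yu} and Rousset \cite{Ro}. They require the strength of the shock to be bounded below.

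The inviscid construction of a shock that starts with zero strength goes back to Lebaud \cite{Le} for the $p$-system. For $n\times n$ systems it was carried out by Ding and Yin \cite{DY} for small data and by Yin and Zhu \cite{YZ} for simple-wave data. Buckmaster, Drivas, Shkoller and Vicol \cite{BDSV} showed, for the Euler equations in azimuthal symmetry, that weaker singularities leave the formation point along the other characteristics. These singularities have no scalar counterpart.

For scalar viscous equations, Il'in \cite{Il} studied the birth of a shock by matched expansions and expressed the leading inner term through a Pearcey integral; see also \cite{DE}. Chaturvedi and Graham \cite{CG} proved the sharp rate $\nu^{1/4}$ for Burgers up to $t=0$. Bressan, Caravenna and Shen \cite{BCS} identified the local rescaled limits for scalar convex laws.

Two results are closest to ours. Anderson, Chaturvedi and Graham \cite{ACG1,ACG2} treated systems, with general viscosity matrices, for $t\le0$. They left the period of shock development as an open problem. Wang, Yang and Zhang \cite{WYZ} crossed $t=0$ for the Burgers equation. With $x=s(t)$ the shock curve, they proved that
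\begin{equation}\label{eq:WYZ}
|\un-\uz|\lesssim\nu^{1/4}+\sqrt t\,e^{-c\sqrt t\,|x-s(t)|/\nu},\qquad0\le t\le\be .
\end{equation}
They expected the same for scalar convex fluxes and left systems open. We prove \eqref{eq:WYZ}, in a stronger form, for the systems \eqref{eq:visc}.

\subsection{Main results}
Our hypotheses concern only the flux and the inviscid solution for $t\le0$.

\begin{ass}\label{ass}\leavevmode
\begin{enumerate}
\item[(H1)] The flux $f$ is smooth on an open convex set $\ml U\subset\R^n$, and $A=Df$ has real eigenvalues $\lambda_1<\dots<\lambda_n$.
\item[(H2)] The inviscid solution $\uz:[\tin,0]\times\R\to\ml U$ is continuous, is smooth except at $(0,0)$, and $\pa_x\uz$ has bounded support.
\item[(H3)] For some $p$, the $p$-characteristics near the origin can be written as $x=\eta(t,y)$, with $\eta(0,0)=0$, so that $\eta$ and $U(t,y)=\uz(t,\eta(t,y))$ are smooth up to $t=0$.
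\item[(H4)] At $(t,y)=(0,0)$ we have $\eta_y=\eta_{yy}=0$ and $\eta_{ty}<0<\eta_{yyy}$.
\item[(H5)] We have $\uz(0,0)=0$, $f(0)=0$, $\lambda_p(0)=0$ and $\eta=y^3-ty+O(t^2+y^4)$.
\end{enumerate}
\end{ass}

Condition (H5) is a normalization. It is achieved by translating $u$ and $f$, making a Galilean change of frame, dilating $y$, and dilating $(t,x,\nu)$ by a common factor. The equation gives $\eta_yU_t+(A-\lambda_p)U_y=0$ and $\eta_{ty}=\nabla\lambda_p\cdot U_y$. Hence $r=-U_y(0,0)$ satisfies
\[
A(0)r=0,\qquad\nabla\lambda_p(0)\cdot r=1 .
\]

In Proposition~\ref{prop:inv} we continue $\uz$ past $t=0$ as a weak solution with one Lax $p$-shock $x=s(t)$. We put $s=0$ for $t\le0$ and $\xi=x-s(t)$. Let $\fy(t,\xi)$ be the root of $y^3-ty=\xi$ that has the sign of $\xi$. The two model solutions of the Burgers equation, inviscid and viscous, are
\begin{equation}\label{eq:model}
\fu=-\fy,\qquad
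\fu^\nu=-\frac{\int_\R ye^{\ml G/2\nu}\,\md y}{\int_\R e^{\ml G/2\nu}\,\md y},\qquad
\ml G=\xi y+\frac{ty^2}2-\frac{y^4}4 .
\end{equation}
We write $t_+=\max\{t,0\}$ and use the scales
\[
\fd=(3\fy^2-t)^{1/2}\asymp|t|^{1/2}+|\xi|^{1/3},\qquad
\fD=(\fd^4+\nu)^{1/4},\qquad\tau=(t^2+\nu)^{1/4}.
\]
Note that $\nu^{1/4}\le\tau\le\fD$.

\begin{theorem}\label{thm}
Let Assumption~\ref{ass} hold and let $\frac38<\theta<\frac12$. There are $\be,\nu_0>0$ such that, for $0<\nu\le\nu_0$, the solution of \eqref{eq:visc} exists on $[\tin,\be]\times\R$. It satisfies the following estimates there, with constants independent of $\nu,t,x$.
\begin{enumerate}
\item[(i)] The error obeys
\[
|\un-\uz|\lesssim\frac{\nu}{\fD^3}+\Big(\frac\nu\tau\Big)^\theta+\sqrt{t_+}\,e^{-\sqrt{t_+}|\xi|/4\nu}.
\]
In particular, \eqref{eq:WYZ} holds.
\item[(ii)] Its leading term is universal:
\[
\big|\un-\uz-(\fu^\nu-\fu)(t,\xi)\,r\big|\lesssim\Big(\frac\nu\tau\Big)^\theta+t_+^{3\theta/2}\,e^{-\sqrt{t_+}|\xi|/4\nu}.
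\]
\item[(iii)] For each fixed $\xi_1>0$,
\[
\int_{|\xi|\le\xi_1}|\un-\uz|\,\md x=|r|\,\nu\log\frac1{t^2+\nu}+O(\nu).
\]
\end{enumerate}
\end{theorem}

\begin{remark}
For a simple wave, $\eta=y+(t-\tin)\lambda_p(u_0(y))$ before normalization. Then (H3) is automatic, and (H4) says that $(\lambda_p\circ u_0)'$ has a nondegenerate negative minimum. So the theorem covers the data of \cite{WYZ}, all smooth scalar fluxes, and large simple waves of any system satisfying (H1), such as the compressible Euler equations. The stability of this kind of shock formation near simple waves is the subject of \cite{ACG1}. We need no convex entropy and no condition on the other families.
\end{remark}

\begin{remark}
The first two terms in (i) are at most $\nu^{1/4}$, and their sum is $o(\nu^{1/4})$ as soon as $\fd\gg\nu^{1/4}$. At a fixed positive time it is $O(\nu^\theta)$. Thus (i) improves \eqref{eq:WYZ} for Burgers too. For $t\ge0$ we have $\sup_\xi|\fu^\nu-\fu|\asymp\tau$, while the right side of (ii) is $O(\tau^{3\theta})$ with $3\theta>1$. Hence
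\[
\|(\un-\uz)(t)\|_{L^\infty}\asymp\nu^{1/4}+\sqrt t
\]
for small $t\ge0$ and $\nu$. We do not claim that the remainder $(\nu/\tau)^\theta$ is optimal.
\end{remark}

\begin{remark}
For $t\le0$, the expansion of \cite{ACG2} is more precise than Theorem~\ref{thm} and allows degenerate viscosity. The new range is $t>0$. Our proof uses that the viscosity matrix is the identity, as in \cite{BB,GX,Yu}. It does not cover the physical viscosity of the Navier--Stokes equations.
\end{remark}

\section{Proof Overview}
\subsection{The approximate solution}
The expansions of \cite{CG,ACG2,WYZ} have arbitrarily high order. This is possible because $\uz$ is smooth away from the formation point and the shock. For a system and $t>0$, the shock sends waves of size $t^{3/2}$ into the other families, and one expects second derivatives of $\uz$ to blow up like $\mathrm{dist}^{-1/2}$ along the outgoing characteristics. They then belong to $L^q$ only for $q<2$. In Section~3 we construct $\uz$ with this regularity.

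We therefore use a low-order approximation. We add to $\uz$ the model error $(\fu^\nu-\fu)r$, and in the shock layer we replace the Burgers travelling wave by that of the system. No outer corrector and no phase shift is computed. This is done in Sections~4 and~5.

\subsection{The flux of the error}
The error $v=\un-\ua$ satisfies a conservation law $v_t=Z_\xi$. The main estimate is
\[
\|Z(t)\|_{L^q}\lesssim\nu,\qquad q=\frac1{1-\theta}\in\Big(\frac85,2\Big).
\]
The flux $Z$ is a better unknown than $v$, because a steady translation of a steady layer leaves it unchanged. We recover $v$ from $Z$ by solving an ordinary differential equation in $\xi$, whose free constant is fixed by the mass near the shock. The condition $q<2$ accommodates the outgoing singularities. The condition $q>\frac32$ makes $v$ small compared with $\fu^\nu-\fu$ at the formation scale, and $q>\frac85$ only simplifies the bootstrap.

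The equation for $Z$ has a source of size $\fD^{-1}|v|$, which is critical for the scaling. For $t\le0$ we control it by an energy estimate for $\fD v$, which is dissipative because $q<2$. For $t\ge0$ we use a bounded weight that decreases quickly along the incoming characteristics, together with Hardy's inequality in time. The other families are handled by weights of the type introduced by Goodman \cite{Go}. These arguments occupy Sections~6 and~7.

\subsection{Notation}
All functions are regarded as functions of $(t,\xi)$, and $\pa_t$ is taken at fixed $\xi$. The flux in this frame is $F(u)=f(u)-\dot su$. Traces at $\xi=0^\pm$ are written $G_\pm$, and $[G]=G_+-G_-$. The index $j$ always denotes a family other than $p$; for $n=1$ such components are absent. We fix smooth dual bases of eigenvectors $r_i(u),\ell_i(u)$ with $r_p(0)=r$, and put $\ell=\ell_p(0)$. Then
\begin{equation}\label{eq:alg}
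A(0)r=0,\qquad\ell A(0)=0,\qquad\ell r=\ell D^2f(0)(r,r)=1 .
\end{equation}
Finally, $\chi$ is a smooth even cutoff with values in $[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

\section{Inviscid Structure}
This section compares $\uz$ with $\fu r$. Section~3.1 treats $t\le0$, using the gauge of \cite{CG,ACG1,WYZ}. Section~3.2 constructs the solution for $t>0$. We write
\[
h=\uz-\fu r .
\]

\subsection{Homogeneous gauge}
Off the half-line $\{t\ge0,\ \xi=0\}$, the definition of $\fy$ gives
\begin{equation}\label{eq:gauge}
\begin{gathered}
\fu_\xi=-\fd^{-2},\qquad(\pa_t+\fu\pa_\xi)\fy=0,\qquad(\pa_t+\fu\pa_\xi)\fd^2=-1,\qquad\pa_\xi\fD^4=12\fy,\\
|\pa_t^k\pa_\xi^l\fu|\lesssim\fd^{1-2k-3l},\qquad|\fD_t|\lesssim\fD^{-1},\qquad|\fD_\xi|\lesssim\fD^{-2}.
\end{gathered}
\end{equation}
For $t\ge0$ we have $t\le\fy^2$ and $2\fy^2\le\fd^2\le3\fy^2$. The function $\fd^{-\kappa}$ is locally integrable in $(t,\xi)$ for $\kappa<5$, and $\int\fD^{-\kappa}\md\xi\lesssim\tau^{3-\kappa}$ for $\kappa>3$.

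\begin{lemma}\label{lem:pre}
For $t\le0$ and all $k,l$, we have $|\pa_t^k\pa_\xi^lh|\lesssim\fd^{2-2k-3l}$. Near the origin the same bound holds for $y-\fy$, where $y(t,\cdot)$ is the inverse of $\eta(t,\cdot)$.
\end{lemma}

\begin{proof}
The function $\kappa^{-3}\eta(\kappa^2t,\kappa y)$ is smooth up to $\kappa=0$, where it equals $y^3-ty$. The $y$-derivative of this limit is $\fd^2$. By the implicit function theorem, $\kappa^{-1}y(\kappa^2t,\kappa^3\xi)=\fy+O(\kappa)$ with all derivatives on $\{t\le0,\ \frac12\le\fd\le2\}$. This is the bound for $y-\fy$. Since $U=-yr+O(|t|+y^2)$ is smooth, the bound for $h$ follows near the origin. Elsewhere it follows from (H2) and \eqref{eq:gauge}.
\end{proof}

\subsection{Shock development}
Shock development for $n\times n$ systems is proved in \cite{DY,YZ} for particular classes of data. We need it under Assumption~\ref{ass} and with bounds on second derivatives, so we give a proof.

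\begin{prop}\label{prop:inv}
There are $\varepsilon_0>0$, a curve $s\in W^{2,\infty}(\tin,\varepsilon_0)$ vanishing for $t\le0$, and a continuation of $\uz$ to $t\le\varepsilon_0$ as a weak solution with values in a compact subset of $\ml U$. Its only discontinuity is a Lax $p$-shock on $\{t>0,\ \xi=0\}$. For $\xi\ne0$,
\begin{gather}
|h|+\fd^2|h_t|+\fd^3|h_\xi|\lesssim\fd^2,\label{eq:h1}\\
\iint_{0<|\xi|\le1}\fd^{q-2}\big(|h_{tt}|+\fd|h_{t\xi}|\big)^q\,\md\xi\,\md t+\sum_\pm\int_0^{\varepsilon_0}t^{\frac{q+1}2}|\ddot h_\pm|^q\,\md t<\infty,\label{eq:h2}
\end{gather}
where the derivatives are weak derivatives. For each $\rho>0$ there is $\varepsilon(\rho)>0$ such that $\uz$ is a smooth function of $(t,x)$ on $\{|x|\ge\rho,\ t\le\varepsilon(\rho)\}$, and $\pa_x\uz$ has bounded support.
\end{prop}

We work on
\[
\Omega=\{0\le t\le\varepsilon_0,\ 0<|\xi|\le\rho_0-\Lambda t\},\qquad\Lambda=1+\max_i|\lambda_i(0)|,\qquad\varepsilon_0\le\rho_0/8\Lambda,
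\]
with $\rho_0$ small. The following lemma will be applied to the families $j\ne p$.

\begin{lemma}\label{lem:side}
Suppose that $b$ has a fixed sign on $\Omega$, that $\Lambda^{-1}\le|b|\lesssim1$, and that $|b_t|\lesssim|\xi|^{-1/3}$. Let $J(0)=0$. The solution of
\[
\psi_\xi+b\psi_t=G,\qquad\psi|_{t=0}=0,\qquad[\psi]=J(t)
\]
satisfies
\[
\|\psi\|:=\sup_\xi\|\psi_t\|_{L^q_t}\lesssim\|G(0,\cdot)\|_{L^q}+\|G_t\|_{L^1_\xi L^q_t}+\|\dot J\|_{L^q}.
\]
The supremum includes $\xi=0^\pm$.
\end{lemma}

\begin{proof}
Let $\xi'\mapsto T(\xi';t,\xi)$ be the characteristic through $(t,\xi)$. Followed backward in time, it stays in $\overline\Omega$ and reaches $t=0$ at a point $\xi_0(t,\xi)$. Then
\[
\psi(t,\xi)=\int_{\xi_0}^\xi G(T,\xi')\,\md\xi'\pm J(T(0;t,\xi)),
\]
where the last term is present only if the characteristic crosses $\xi'=0$. Since $|\xi|^{-1/3}$ is integrable, $\pa_tT\asymp1$ and $|\pa_t\xi_0|\asymp1$. Differentiate in $t$ and apply Minkowski's inequality. The last term produces no point mass because $J(0)=0$.
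\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:inv}]
\emph{1. Coordinates.} Near $u=0$ use the coordinates $(a,z)$, where $a=\lambda_p(u)$ and $z\in\R^{n-1}$ consists of $p$-Riemann invariants vanishing at $0$. The system becomes
\begin{equation}\label{eq:az}
Da=\beta(a,z)Dz,\qquad z_t+(\sC(a,z)-\dot s)z_\xi=0,\qquad D=\pa_t+(a-\dot s)\pa_\xi .
\end{equation}
Here $\beta$ and $\sC$ are smooth, and $\sC$ has the eigenvalues $\lambda_j$. Indeed, $\pa_a$ is a $p$-eigenvector, so $Da$ is a multiple of $z_\xi=(a-\sC)^{-1}Dz$. By the second-order contact of shock and rarefaction curves \cite{La}, the Rankine--Hugoniot conditions for a weak $p$-shock read
\begin{equation}\label{eq:RH}
[z]=[a]^3\Psi,\qquad\dot s=\tfrac12(a_-+a_+)+[a]^2\Sigma,
\end{equation}
with $\Psi,\Sigma$ smooth functions of $(a_-,a_+,z_-)$.

Let $\fu^\pm$ be the smooth continuation of $\fu|_{\pm\xi>0}$ to $\pm\xi>-\frac13t^{3/2}$. We replace $a$ by $\phi=x-ta+a^3$, so that $a=\fu^\pm(t,\xi+s-\phi)$. The first equation in \eqref{eq:az} becomes
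\[
D\phi=BDz,\qquad B=(3a^2-t)\beta .
\]
By Lemma~\ref{lem:pre}, the datum $\phi_0=\phi(0,\cdot)$ satisfies $|\pa_\xi^l\phi_0|\lesssim|\xi|^{4/3-l}$. For $t\le0$, $Dz$ is smooth in $(t,y)$, and hence so is $z_t=(I-a\sC^{-1})^{-1}Dz$. Therefore $z_{t\xi}=-(\sC^{-1}z_t)_t=O(\fd^{-1})$. Thus $\zeta_0=z_t(0,\cdot)$ is continuous and $|\zeta_0'|\lesssim|\xi|^{-1/3}$.

\emph{2. The iteration set.} Within this proof, $h$ stands for $(a-\fu,z)$. Put
\begin{gather*}
|G|_1=|G|+\fd^2|G_t|+\fd^3|G_\xi|,\qquad g[G]=\fd^2|G_{tt}|+\fd^3|G_{t\xi}|+\fd^4|G_{\xi\xi}|,\\
N(h)^q=\iint_\Omega\fd^{-4}g[h]^q+\sum_\pm\int_0^{\varepsilon_0}t^{-1/2}|t\ddot h_\pm|^q\,\md t .
\end{gather*}
Let $\ml X$ be the set of pairs $(\hat s,\hat h)$ such that $\hat h$ takes the given data at $t=0$, $\hat s(0)=\hat s'(0)=0$, and
\[
|\hat s''|\le M,\qquad|\hat h|_1\le M\fd^2,\qquad N(\hat h)\le1 .
\]
We take $M$ large, and then $\rho_0$ so small that $M^2\fd\ll1$ on $\Omega$. The implicit constants below are then independent of $M,\rho_0,\varepsilon_0$. The set $\ml X$ is convex and contains $(0,h(0,\fy^3))$. It is compact for uniform convergence of $\hat s'$ and $\hat h$. A hat on a coefficient means evaluation at $\hat u=(\hat a,\hat z)$, and $\hat g=g[\hat h]$. We now define a map $(\hat s,\hat h)\mapsto(s,h)$.

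\emph{3. The component $z$.} We solve
\begin{equation}\label{eq:zlin}
z_t+(\hat\sC-\hat s')z_\xi=0,\qquad[z]=[\hat a]^3\hat\Psi
\end{equation}
with the given data. We seek $z$ with $z_\xi=-\hat\sC^{-1}\zeta$ and $z_t=(I-\hat s'\hat\sC^{-1})\zeta$. It suffices that $\zeta|_{t=0}=\zeta_0$ and
\begin{equation}\label{eq:zeta}
\zeta_\xi+(\pa_t-\hat s'\pa_\xi)(\hat\sC^{-1}\zeta)=0,\qquad[(I-\hat s'\hat\sC^{-1})\zeta]=\big([\hat a]^3\hat\Psi\big)' .
\end{equation}
Let $\psi=(\psi_j)$ be the coordinates of $\zeta-\zeta_0$ in a smooth eigenbasis of $\hat\sC$. Then \eqref{eq:zeta} becomes
\[
\pa_\xi\psi_j+(\hat\lambda_j-\hat s')^{-1}\pa_t\psi_j=(E\psi+G)_j,\qquad[\psi]=J+H_-\psi_-+H_+\psi_+,
\]
with $\psi|_{t=0}=0$ and $J(0)=0$. The matrix $E$ is linear in $\hat u_t$ and $\hat u_\xi$. The source $G$ is linear in $\zeta_0'$ and $\hat u_t-\hat s'\hat u_\xi$. Hence
\begin{gather*}
|E|\lesssim|\xi|^{-2/3},\qquad|G|\lesssim|\xi|^{-1/3},\qquad|E_t|+|G_t|\lesssim\fd^{-4}+\fd^{-3}\hat g+|\xi|^{-2/3},\\
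|H_\pm|+t|\dot H_\pm|\lesssim\sqrt t,\qquad|\dot J|\lesssim t^{-1/2}+\textstyle\sum_\pm t|\hat h_\pm''| .
\end{gather*}
Since $q<2$, we have $\|\dot J\|_{L^q}\lesssim1$, and $\|\fd^{-4}\|_{L^q_t}\lesssim|\xi|^{(2/q-4)/3}$ is integrable. Since $q>\frac32$,
\[
\|\fd^{-3}\hat g\|_{L^1_\xi L^q_t}\lesssim\||\xi|^{-1/3}\|_{L^{q/(q-1)}}\|\fd^{-2}\hat g\|_{L^q}\lesssim1 .
\]
Also $|\psi|\le\varepsilon_0^\theta\|\psi\|$. So in Lemma~\ref{lem:side} the terms containing $\psi$ contribute at most $C(\varepsilon_0^\theta+\rho_0^{1/3})\|\psi\|$. A Neumann series gives a solution with $\|\psi\|\lesssim1$. By \eqref{eq:zeta}, $|\zeta_t|+|\zeta_\xi|\lesssim\fd^{-1}+|\psi_t|$. We conclude that
\begin{equation}\label{eq:zest}
|z_t|+|z_\xi|\lesssim1,\qquad|z|_1\lesssim\fd^2,\qquad|z_{tt}|+|z_{t\xi}|\lesssim\fd^{-1}+|\psi_t|,\qquad|z_{\xi\xi}|\lesssim\fd^{-2}+|\psi_t| .
\end{equation}

\emph{4. The component $\phi$.} Let $\hat\mu=\hat a-\hat s'$. We solve
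\begin{equation}\label{eq:philin}
(\pa_t+\hat\mu\pa_\xi)\phi=\hat B(\pa_t+\hat\mu\pa_\xi)z,\qquad\phi|_{t=0}=\phi_0 .
\end{equation}
We seek $\phi$ with $\phi_\xi=\omega+\hat Bz_\xi$ and $\phi_t=-\hat\mu\omega+\hat Bz_t$. The compatibility condition is
\[
\omega_t+(\hat\mu\omega)_\xi=\hat B_\xi z_t-\hat B_tz_\xi,
\]
and the data satisfy $|\omega|+\fd^3|\omega_\xi|\lesssim\fd$.

Along a characteristic of $\hat\mu$ we have $|\md\fy/\md t|=|\hat\mu-\fu|\fd^{-2}\lesssim M$. As $t\le\fy^2$, backward characteristics reach $t=0$ without meeting $\xi=0$, and $\fd$ changes along them by a bounded factor. They last a time $O(\fd^2)$ and $|\hat\mu_\xi|\lesssim\fd^{-2}$, so the Jacobian of the flow is comparable to $1$. Since $|\hat B|_1\lesssim\fd^2$, we get $|\omega|\lesssim\fd$. Differentiating in $\xi$ and using \eqref{eq:zest},
\[
\fd^4\big|(\pa_t+\hat\mu\pa_\xi+2\hat\mu_\xi)\omega_\xi\big|\lesssim1+\fd\hat g+\fd^3|\psi_t| .
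\]
Integrate along characteristics and use H\"older's inequality. On $\xi=0^\pm$ the measure $|\hat\mu|\,\md t$ is comparable to Lebesgue measure on the initial points. Therefore
\begin{equation}\label{eq:om}
\iint_\Omega\fd^{-4}|\fd^2\omega_\xi|^q+\sum_\pm\int t^{-1/2}|t(\omega_\xi)_\pm|^q\,\md t
\lesssim\int_{|\xi|\le\rho_0}|\xi|^{-2/3}+\iint_\Omega\fd^{-4}\big(1+\fd\hat g+\fd^2|\psi_t|\big)^q\lesssim\rho_0^{1/3}.
\end{equation}
The last step uses $\fd^{2q-4}\lesssim|\xi|^{-1/3}$. Since $\omega_t=-\hat\mu\omega_\xi+O(\fd^{-1})$, we obtain
\begin{equation}\label{eq:phiest}
|\phi|_1\lesssim\fd^4,\qquad g[\phi]\lesssim\fd^2\big(1+\fd^2|\omega_\xi|+\fd^2|\psi_t|\big).
\end{equation}

\emph{5. The shock curve and the fixed point.} Define $s$, with $s(0)=0$, by
\[
\dot s+\frac s{2t}=\Pi:=\frac{\hat s}{2t}+\frac12\sum_\pm\fu^\pm(t,\hat s-\phi_\pm)+[\hat a]^2\hat\Sigma .
\]
We have $\fu^\pm(t,x)=\mp\sqrt t-x/2t+t^{-5/2}x^2Q^\pm(xt^{-3/2})$ with $Q^\pm$ smooth. The terms of $\Pi$ that are linear in $\hat s$ cancel, so $|\Pi|+t|\dot\Pi|\lesssim t+M^2t^{3/2}\lesssim t$. From $s=t^{-1/2}\int_0^t\sqrt{t'}\,\Pi\,\md t'$ we get $|s|+t|\dot s|+t^2|\ddot s|\lesssim t^2$.

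Finally set $a=\fu^\pm(t,\xi+s-\phi)$. By \eqref{eq:zest} and \eqref{eq:phiest},
\[
|h|_1\lesssim\fd^2,\qquad g[h]\lesssim1+\fd^2|\omega_\xi|+\fd^2|\psi_t| .
\]
On $\xi=0^\pm$ the second bound holds for $t|\ddot h_\pm|$. By \eqref{eq:om}, $N(h)^q\lesssim\rho_0^{1/3}$. Hence $(s,h)\in\ml X$.

Locally Lipschitz solutions of \eqref{eq:zlin} and \eqref{eq:philin} with the above bounds are unique, by integration along characteristics. They pass to the limit when the coefficients converge uniformly. By compactness, the map is continuous on $\ml X$. Schauder's theorem gives a fixed point, which solves \eqref{eq:az} and \eqref{eq:RH}. The Lax inequalities hold because $a_\pm=\mp\sqrt t+O(t)$ and $\dot s=O(t)$.

On $\{|x|\ge\rho\}$ the data at $t=0$ are smooth, and the classical local solution agrees with ours for a short time, by uniqueness of Lipschitz solutions. After decreasing $\varepsilon_0$, we glue the two solutions. Returning to the variable $u=ar+O(a^2+|z|)$ gives \eqref{eq:h1}. It also gives \eqref{eq:h2}, by Lemma~\ref{lem:pre} and because $q+2<4$ and $\frac{q+1}2>q-\frac12$.
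\end{proof}

\section{Inner and Shock Profiles}
We now estimate the two building blocks of the approximation. Section~4.1 treats the model error $\fw=\fu^\nu-\fu$, and Section~4.2 the travelling wave of the system. Put
\[
\Oin=\{|t|\le2\nu^{1/2},\ |\xi|\le2\nu^{3/4}\},\qquad\iota=\mathbf 1_{\{t>2\sqrt\nu\}} .
\]
The indicator $\iota$ only distinguishes two cases and is never differentiated. For $t>0$ let
\[
Y=\frac{\sqrt t\,\xi}\nu,\qquad\mf L=\sqrt t\Big(\sgn Y-\tanh\frac Y2\Big).
\]
Outside $\Oin$ we have $\fd\asymp\fD$. For $t\ge\sqrt\nu$ we have $\sqrt t\le\fD\lesssim\sqrt t\,(1+|Y|)$. So $\sqrt t$ and $\fD$ may be interchanged in terms that decay exponentially in $Y$, at a small cost in the rate.

\subsection{The inner profile}
The profile $\fu^\nu$ is that of \cite{Il,CG}. Define
\[
\mf W=-2\nu\log I,\qquad I=(4\pi\nu)^{-1/2}\int_\R e^{(\ml G(y)-\ml G(\fy))/2\nu}\,\md y .
\]
Since $\int e^{\ml G/2\nu}\md y$ solves the heat equation,
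\begin{equation}\label{eq:burg}
\mf W_\xi=\fw,\qquad\mf W_t+\tfrac12(\fu^\nu)^2-\tfrac12\fu^2=\nu\fu^\nu_\xi .
\end{equation}

\begin{lemma}\label{lem:P}
On $\Oin$ we have $|\pa_t^k\pa_\xi^l\fu^\nu|\lesssim\fD^{1-2k-3l}$. Outside $\Oin$,
\begin{gather*}
\mf W=\nu\log\fd^2-2\iota\nu\log(1+e^{-|Y|})+\mf R,\\
|\pa_t^k\pa_\xi^l\mf R|\lesssim\nu^2\fd^{-4-2k}\Big(\fd^{-3l}+\iota(\sqrt t/\nu)^le^{-|Y|/2}\Big).
\end{gather*}
In particular, outside $\Oin$ the function $\mf q=\fw-\iota\mf L$ satisfies
\begin{equation}\label{eq:q}
|\mf q|+\fD^2|\mf q_t|\lesssim\nu\fD^{-3},\qquad|\mf q_\xi|\lesssim\nu\fD^{-6}+\iota t^{-1}e^{-|Y|/2}.
\end{equation}
\end{lemma}

\begin{proof}
The statements are invariant under $(t,\xi,\nu)\mapsto(\kappa^2t,\kappa^3\xi,\kappa^4\nu)$. The first follows by scaling to $\nu=1$. For the second, scale to $\fd=1$ and assume $\xi\ge0$ by symmetry. Then $\nu$ is bounded, and only small $\nu$ needs an argument. Fix a small $c>0$.

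Suppose first that $t\le0$ or $\xi\ge ct^{3/2}$. On this compact set, $\fy$ is the unique maximum point of $\ml G$, and $\ml G''(\fy)=-\fd^2$. Laplace's method gives $I=\fd^{-1}(1+O(\nu))$, with all derivatives. If $\iota=1$, then $\xi\gtrsim1$ and $Y\gtrsim\nu^{-3/4}$. The term containing $Y$ and its derivatives are then smaller than any power of $\nu$.

Suppose next that $0\le\xi\le ct^{3/2}$, so that $t\asymp1$ and $\iota=1$. Now $\ml G$ has two nondegenerate local maxima. Their values differ by $\Delta=2\sqrt t\,\xi+O(\xi^3)$, a smooth odd function of $\xi$. Splitting the integral at $y=0$ gives $I=I_1+I_2e^{-\Delta/2\nu}$. Here $I_1,I_2$ are positive and smooth in $(t,\xi,\nu)$ up to $\nu=0$, $I_1=\fd^{-1}(1+O(\nu))$, and $I_1=I_2$ at $\xi=0$. Thus
\[
\mf W=-2\nu\log I_1-2\nu\log(1+e^{-Y-\nu\vartheta}),\qquad
\nu\vartheta=\frac{\Delta-2\sqrt t\,\xi}{2\nu}-\log\frac{I_2}{I_1}=O(\nu^2Y^3+\nu Y).
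\]
We have $|\nu\vartheta|\le Y/4$, and the derivatives $\pa_t^k(\nu\pa_\xi)^l\vartheta$ are bounded by polynomials in $Y$. The mean value theorem gives the bound on $\mf R$.
\end{proof}

\subsection{The shock profile}
\begin{lemma}\label{lem:L}
After decreasing $\varepsilon_0$, for $0<t\le\varepsilon_0$ there is a function $L(t,\xi)$ with
\begin{equation}\label{eq:L}
\nu L_\xi=F(\uz_\pm+L)-F(\uz_\pm)\quad\text{for }\pm\xi>0,\qquad[L]=-[\uz].
\end{equation}
The difference $\ml N=L-\mf Lr$ satisfies, for $k\le1$ and $l\le1$,
\begin{equation}\label{eq:N}
|\pa_t^k\pa_\xi^l\ml N|\lesssim t^{1-k}(\sqrt t/\nu)^le^{-|Y|/2},\qquad
|\ml N_{tt}|\lesssim\big(t^{-1}+|\ddot h_-|+|\ddot h_+|\big)e^{-|Y|/2}.
\end{equation}
\end{lemma}

\begin{proof}
We use the center manifold construction of weak shock profiles \cite{MP}. Parametrize weak $p$-shocks $(u_-,u_+)$, and their speeds $\sigma$, smoothly by $u_-$ and $\alpha=\frac12\ell(u_--u_+)$. Adjoin these parameters to the equation
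\[
\Phi'=f(\Phi)-f(u_-)-\sigma(\Phi-u_-).
\]
It has a center manifold $\Phi=\ml C(\varphi;u_-,\alpha)$ of any prescribed finite smoothness, where $\varphi=\alpha+\ell(\Phi-u_-)$ and $\ml C_\varphi(0)=r$. The rest points $u_\mp$ lie on it, at $\varphi=\pm\alpha$. So the reduced equation is $\varphi'=\frac12(\varphi^2-\alpha^2)\kappa(\varphi;u_-,\alpha)$, and $\kappa(0)=1$ by \eqref{eq:alg}. Write $\varphi=\alpha\psi(\alpha\,\cdot)$, with
\[
\psi'=\tfrac12(\psi^2-1)\kappa(\alpha\psi;u_-,\alpha),\qquad\psi(0)=0 .
\]
This problem depends regularly on the parameters, and its rest points are hyperbolic with rates close to $1$. When the parameters vanish, $\psi=-\tanh(\cdot/2)$.

Take $u_\pm=\uz_\pm(t)$ and $L=\Phi(\xi/\nu)-u_\pm$. Then $L=\sqrt t\,\Xi(Y;\pi)$ with $\pi=(u_-,\alpha,\alpha t^{-1/2}-1)$. On each half-line, $\Xi$ and its derivatives of order at most three are $O(e^{-3|Y|/4})$. Moreover $\sqrt t\,\Xi(Y;0)=\mf Lr$. Since $\alpha=\sqrt t-\frac12\ell[h]$, \eqref{eq:h1} gives
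\[
|\pi|+t|\dot\pi|\lesssim\sqrt t,\qquad|\ddot\pi|\lesssim t^{-3/2}+t^{-1/2}(|\ddot h_-|+|\ddot h_+|).
\]
The chain rule now gives \eqref{eq:N}.
\end{proof}

\section{The Approximate Solution}
Here we assemble the profiles and estimate the residual. We cut off at the level of primitives, so that the residual is an exact derivative. Let $\chi_1=\chi(t/\nu^{1/2})$, $\chi_2=\chi(\xi/\nu^{3/4})$ and $\chi_3=\chi(\xi/t^{3/2})$. Define
\[
W_1=\mathbf 1_{\{t>0\}}(1-\chi_1)\chi_3\int_0^\xi\ml N-\chi_1\chi_2\int_0^\xi h,\qquad
W=\chi(\xi)\mf Wr+W_1,\qquad\ua=\uz+W_\xi .
\]
For $|\xi|\le1$ we have $\ua=\fu^\nu r+\ha$, where $\ha=h+\pa_\xi W_1$. This function is continuous across $\xi=0$, because $[\ml N]=-[h]$. Since $\uz$ is a weak solution,
\begin{equation}\label{eq:R}
\ua_t+F(\ua)_\xi-\nu\ua_{\xi\xi}=R_\xi,\qquad R=W_t+F(\ua)-F(\uz)-\nu\ua_\xi .
\end{equation}

\begin{prop}\label{prop:app}
Let $\varepsilon_0$ and $\nu$ be small. Then $\ua$ is Lipschitz, and $\ua_t$, $\ua_\xi$ and $R$ are supported in a fixed bounded set. With $\Gamma=\iota\frac t{2\nu}\sech^2\frac Y2$, we have
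\begin{gather}
|\ua-\uz-\fw r|\lesssim\nu\fD^{-2}+\iota te^{-|Y|/2},\qquad|\ua_t|\lesssim\fD^{-1},\label{eq:app1}\\
|\ua_\xi+(\fD^{-2}+\Gamma)r|\lesssim\fD^{-1}+\nu\fD^{-6}+\iota\big(t^{-1}+t^{3/2}\nu^{-1}\big)e^{-|Y|/2}.\label{eq:app2}
\end{gather}
There is $\varrho\ge0$ with $\iint\fD^{2q-2}\varrho^q\lesssim1$ such that
\begin{equation}\label{eq:res}
\fD|R|+|\ell R|\lesssim\nu\fD^{-1},\qquad|R_t|\lesssim\nu(\fD^{-4}+\varrho),\qquad\fD|R_t|+|\ell R_t|\lesssim\nu\varrho .
\end{equation}
For $t\le0$,
\begin{equation}\label{eq:resx}
\fD|R_\xi|+|\ell R_\xi|\lesssim\nu\fD^{-4}.
\end{equation}
For each fixed $\rho>0$, we have $|R_\xi|\lesssim\nu$ on $|\xi|\ge\rho$ for small $t\ge0$.
\end{prop}

\begin{proof}
Where $|\xi|$ is bounded below and $t_+$ is small, $\uz$ is smooth in $(t,x)$, $W_1=0$, and $W=O(\nu)$ with all derivatives. This proves the last assertion, and all the others for $|\xi|\ge1$. Assume now that $|\xi|\le1$.

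Write $G\in S^k$ if $|G|+\fD^2|G_t|\lesssim\fD^k$. Then $S^kS^l\subset S^{k+l}$, and $h,\dot s\in S^2$. Call $G$ \emph{admissible} if
\[
|G|\lesssim\nu\fD^{-1}\qquad\text{and}\qquad\iint\fD^{2q-2}|G_t|^q\lesssim\nu^q .
\]
Elements of $\nu S^{-1}$ are admissible, since $q+2<5$. For \eqref{eq:res} it suffices to show that $\ell R$ is admissible, and that $R$ is admissible up to an element of $\nu S^{-2}$. By \eqref{eq:burg},
\begin{equation}\label{eq:R2}
R=\pa_tW_1-\nu\ha_\xi+\big(F(\ua)-\tfrac12(\fu^\nu)^2r\big)-\big(F(\uz)-\tfrac12\fu^2r\big).
\end{equation}

\emph{Terms with second derivatives of $h$.} The function $\nu(1-\chi_1\chi_2)h_\xi$ is admissible by \eqref{eq:h1} and \eqref{eq:h2}. Next, \eqref{eq:h1} and \eqref{eq:N} give $|\pa_tW_1|\lesssim\nu\fD^{-1}$ and
\[
|\pa_t^2W_1|\lesssim\nu\fD^{-3}+\nu t^{-1/2}\big(|\ddot h_-|+|\ddot h_+|\big)\mathbf 1_{\{t>0,\,|\xi|\le2t^{3/2}\}}+\mathbf 1_{\Oin}\Big|\int_0^\xi h_{tt}\Big| .
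\]
The contributions of the last two terms to $\iint\fD^{2q-2}|\pa_t^2W_1|^q$ are bounded by multiples of
\[
\nu^q\sum_\pm\int t^{\frac{q+1}2}|\ddot h_\pm|^q\,\md t\qquad\text{and}\qquad\nu^q\iint_{\Oin}\nu^{\frac{q-2}4}|h_{tt}|^q .
\]
Both are $O(\nu^q)$ by \eqref{eq:h2}. So $\pa_tW_1$ is admissible.

\emph{The region $\Oin$.} Here $\fD^4\asymp\nu$, $\ha\in S^2$, and $\ha_\xi-(1-\chi_1\chi_2)h_\xi\in S^{-1}$. Together with Lemma~\ref{lem:P}, this gives \eqref{eq:app1} and \eqref{eq:app2}. By Taylor's formula and \eqref{eq:alg}, each bracket in \eqref{eq:R2} lies in $S^2=\nu S^{-2}$, and its $\ell$-component lies in $S^3=\nu S^{-1}$. For the second bracket one first obtains these bounds with $\fd$ in place of $\fD$. This suffices, since only nonnegative powers occur. For $t\le0$,
\[
R_\xi=\ha_t-\nu\ha_{\xi\xi}+\big(F(\ua)-\tfrac12(\fu^\nu)^2r\big)_\xi,
\]
and \eqref{eq:resx} follows in the same way from Lemma~\ref{lem:pre}.

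\emph{The complement of $\Oin$.} Here $\chi_1\chi_2=0$. Write
\[
\ua=\uz+\iota L+\mf qr+P,\qquad P=\pa_\xi W_1-\iota\ml N .
\]
We claim that $P\in\nu S^{-2}$ and $P_\xi\in S^{-1}$. If $\iota=0$, then $P$ is supported where $\fD^2\asymp t\asymp\sqrt\nu$, and the claim follows from \eqref{eq:N}. If $\iota=1$, then $P=(\chi_3-1)\ml N+\pa_\xi\chi_3\int_0^\xi\ml N$. The claim follows from \eqref{eq:N} again, because $|Y|\ge t^2/\nu$ on the support of $\chi_3-1$. Now \eqref{eq:app1} and \eqref{eq:app2} follow from \eqref{eq:q}, \eqref{eq:N} and $\iota\mf L_\xi=-\Gamma$.

Insert \eqref{eq:L} and $\nu\mf L_\xi=\fu_\pm\mf L+\frac12\mf L^2$ into \eqref{eq:R2}. We obtain
\[
R=\pa_tW_1-\nu h_\xi-\nu P_\xi+R_1+\iota R_2,
\]
where
\begin{align*}
R_1&=F(\ua)-F(\uz+\iota L)-\mf q\big(\fu+\iota\mf L+\tfrac12\mf q\big)r,\\
R_2&=f(\uz+L)-f(\uz)-f(\uz_\pm+L)+f(\uz_\pm)-(\fu-\fu_\pm)\mf Lr .
\end{align*}
The first three terms of $R$ are admissible. For $0\le\kappa\le1$ let $u_\kappa=\uz+\iota L+\kappa(\mf qr+P)$ and $\fu_\kappa=\fu+\iota\mf L+\kappa\mf q$. Then
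\[
R_1=\int_0^1\big\{(A(u_\kappa)-\dot s)(\mf qr+P)-\fu_\kappa\mf qr\big\}\,\md\kappa .
\]
We have $\fu_\kappa\in S^1$ and $u_\kappa-\fu_\kappa r\in S^2$. By \eqref{eq:alg},
\[
(A(u_\kappa)-\dot s)r\in S^1,\qquad\ell(A(u_\kappa)-\dot s)\in S^1,\qquad\ell(A(u_\kappa)-\dot s)r-\fu_\kappa\in S^2 .
\]
As $\mf q\in\nu S^{-3}$, we get $R_1\in\nu S^{-2}$ and $\ell R_1\in\nu S^{-1}$. For $t\le0$ the same computation applies with $\fD^3\pa_\xi$ in place of $\fD^2\pa_t$, and gives \eqref{eq:resx}.

Finally, $R_2=\ml B(\uz-\uz_\pm,L)-(\fu-\fu_\pm)\mf Lr$, where $\ml B$ is an average of $D^2f$. It satisfies $|\ml B-D^2f(0)|\lesssim\fD$ and $|\ml B_t|\lesssim t^{-1/2}$. Moreover $|\pa_t^k(\fu-\fu_\pm)|\lesssim\nu t^{-3/2-k}|Y|$. So $R_2-\ml B(h-h_\pm,L)$ lies in $\nu S^{-2}$, and its $\ell$-component lies in $\nu S^{-1}$ by \eqref{eq:alg}.

It remains to see that $\ml B(h-h_\pm,L)$ is admissible. We have $|h-h_\pm|\lesssim\nu t^{-1}|Y|$, which handles everything except the term $\ml B(\int_0^\xi h_{t\xi},L)$ in the time derivative. For that term, H\"older's inequality gives
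\[
\int\fD^{2q-2}|L|^q\Big|\int_0^\xi h_{t\xi}\Big|^q\md\xi\lesssim\nu^qt^{q-1}\int|h_{t\xi}|^q\,\md\xi\lesssim\nu^q\int\fd^{2q-2}|h_{t\xi}|^q\,\md\xi,
\]
and \eqref{eq:h2} completes the proof.
\end{proof}

\section{Weighted Energy Estimates}
This section contains the a priori estimates. Section~6.1 states the bootstrap assumption. Section~6.2 estimates the flux $Z$, and Section~6.3 recovers the error from it.

\subsection{Setup and notation}
Let $v=\un-\ua$ and
\begin{equation}\label{eq:Z}
Z=\nu v_\xi-F(\un)+F(\ua)-R=\nu\un_\xi-F(\un)+F(\uz)-W_t .
\end{equation}
By the Rankine--Hugoniot condition, $Z$ is continuous across $\xi=0$, and $v_t=Z_\xi$. With $\ml P=\pa_t+(A(\un)-\dot s)\pa_\xi-\nu\pa_\xi^2$, we have
\begin{align}
\ml PZ&=-\big(A(\un)-A(\ua)\big)\ua_t+\ddot sv-R_t,\label{eq:PZ}\\
\ml Pv&=-\big(A(\un)-A(\ua)\big)\ua_\xi-R_\xi .\label{eq:Pv}
\end{align}
For fixed $\nu$, both $v$ and $Z$ decay rapidly in $\xi$, and $Z_t,Z_{\xi\xi}\in L^q$ by \eqref{eq:res}. We use \eqref{eq:Pv} only for $t\le0$ or away from $\xi=0$. At $t=\tin$, both $v$ and $Z$ are $O(\nu)$ and have bounded support.

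The parameters are chosen in this order: a large $K$, a small $\delta$, a small $\be$, and a small $\nu_0$. The constants $c$, $C$ and those implied by $\lesssim$ are independent of all four. Constants written $C_*$ may depend on $K$ and $\delta$, but not on $\be$ or $\nu$. Set
\[
\se=e^{-\tau|\xi|/8\nu},\qquad m=\fD^{-2}+\frac{t_+}\nu\se,\qquad m_*=\fD^{1-q}m,\qquad k(t)=\tau^{-q}+\nu^{1/2}\tau^{-4}.
\]
Then $\int k\,\md t\lesssim1$, $\iota e^{-|Y|/2}\le\se^2$ and $|\ua_\xi|\lesssim m$. Throughout this section we assume that $\un$ exists on $[\tin,T]$, with $T\le\be$, and that
\begin{equation}\label{eq:boot}
|v|\le\delta\tau,\qquad\|v^\flat\|_{L^2}^2\le\nu^{7/4}\tau^{-2},\qquad\text{where }v^\flat=\big(|v|-\delta\sqrt{t_+}\,\se\big)_+ .
\end{equation}

The letter $\sn$ denotes any function bounded by $C\delta m+C_*k$. Each of
\begin{equation}\label{eq:negl}
1,\qquad\nu\fD^{-6},\qquad\nu\fD^{-3}m,\qquad\nu m^2,\qquad\nu m_*^2,\qquad\fD m,\qquad\fD^{q-1}m,\qquad\mathbf 1_{\{t\ge0\}}\tau^{-2}\se
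\end{equation}
is of this form, even after multiplication by a constant $C_*$. Indeed, the first two are $O(k)$. The next three are $m$ times a factor that tends to zero with $\be$ and $\nu$. The next two are small multiples of $m$ where $\fD$ is small, and are bounded elsewhere. The last is a small multiple of $m$ where $t^2/\nu$ is large, and is at most $C_*k$ elsewhere. Similarly,
\begin{equation}\label{eq:mstar}
C_*m\le\delta m_*+C_*k
\end{equation}
with a larger constant on the right.

We diagonalize at a smoother state $\bar u$, the convolution of $\ua$ in $\xi$ with a nonnegative mollifier of width $\nu/\delta$. Over this distance, $\fD$ and $m$ change by factors $1+O(\delta)$. Put $\mu_i=\lambda_i(\bar u)-\dot s$. Proposition~\ref{prop:app} and Lemma~\ref{lem:P} give
\begin{gather}
|\bar u-\ua|\lesssim\nu m/\delta\le\delta\tau,\quad|\bar u|+|\mu_p|\lesssim\fD,\quad|\bar u_t|\lesssim\fD^{-1},\quad|\bar u_\xi|\lesssim m,\quad\nu|\bar u_{\xi\xi}|\lesssim\delta m,\label{eq:ubar}\\
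|\mu_p-\fu|\lesssim\fD^2+\nu\fD^{-3}+\sqrt{t_+}\,\se+\nu m/\delta,\label{eq:mu}\\
\pa_\xi\mu_p\le-\fD^{-2}-c\,\frac{t_+}\nu\mathbf 1_{\{\tau|\xi|\le\nu\}}+\sn .\label{eq:compr}
\end{gather}
By \eqref{eq:mu} and \eqref{eq:negl}, $C_*\fD^{-3}|\mu_p-\fu|=\sn$.

Fix a small $\rho>0$, independent of $K$ and $\delta$, such that on $\{|t|\le\rho,\ |\xi|\le2\rho\}$
\begin{equation}\label{eq:sign}
\sgn(\lambda_j(0))\,\mu_j\ge c_0\ge\fD,\qquad\text{and}\qquad-\sgn(\xi)\,\mu_p\ge\tfrac13\fD-C\tau\se\quad\text{if }t\ge0 .
\end{equation}
The second bound follows from \eqref{eq:mu}. Indeed $\sqrt3\,|\fu|\ge\fd\ge\fD-\nu\fD^{-3}$, and $\nu\fD^{-3}$ is a small multiple of $\fD$ except where $\fD\lesssim\nu^{1/4}$, where it is $O(\tau\se)$.

For a vector $X$ we write $X_i=\ell_i(\bar u)X$ and $X^\perp=(X_j)_{j\ne p}$. Since $\ell_p(\bar u)=\ell+O(\fD)$, the bounds for $\ell$-components in \eqref{eq:res} and \eqref{eq:resx} also hold for $p$-components. Unmarked integrals are over $\xi\in\R$.

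\subsection{Estimate of the flux}
Define
\[
w_p=\exp\Big(\frac{Kt_+}{\fD^2(t,0)}-\frac{Kt_+}{\fD^2(t,\xi)}\Big),\qquad
w_j=\exp\Big(-\sgn(\lambda_j(0))\int_0^\xi m_*\mathbf 1_{\{|\xi'|\le\rho\}}\,\md\xi'\Big),
\]
and $E_0=\sum_i\int w_i|Z_i|^q$. We have $1\le w_p\le e^K$. Also $w_j\asymp1$, because $q<2$.

\begin{prop}\label{prop:Z}
There is $\gamma(t)\ge0$ with $\int\gamma\,\md t\lesssim1$ such that
\[
\dot E_0+c\int m|Z|^q+cK\mathbf 1_{\{t>0\}}\int w_p\fD^{-2}|Z|^q\le C\int w_p(1+\fD^{-1})|v||Z|^{q-1}+C_*kE_0+C_*\nu^q\gamma .
\]
\end{prop}

We first prove an inequality for one component. For a weight $w\ge0$, put
\[
\ml D_w(X_i)=\nu\int_{\{X_i\ne0\}}w|X_i|^{q-2}|\pa_\xi X_i|^2 .
\]

\begin{lemma}\label{lem:en}
Let $\ml PX=S$, where $X$ decays rapidly and $X_t,X_{\xi\xi}\in L^q$ on the support of $w$. Let $\sqrt w$ be Lipschitz. Then
\begin{align*}
\frac\md{\md t}\int w|X_i|^q+c\,\ml D_w(X_i)\le{}&\int\big(w_t+(\mu_iw)_\xi\big)|X_i|^q+q\int w|X_i|^{q-2}X_iS_i\\
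&+C\mathbf 1_{\{i\ne p\}}\int wm|X||X_i|^{q-1}\\
&+C\delta\sum_l\ml D_w(X_l)+\int\Big(\sn w+C\nu\frac{w_\xi^2}w\Big)|X|^q .
\end{align*}
\end{lemma}

\begin{proof}
With $\ell_i=\ell_i(\bar u)$, we have
\[
(\pa_t+\mu_i\pa_\xi-\nu\pa_\xi^2)X_i=S_i+\big((\pa_t+\mu_i\pa_\xi-\nu\pa_\xi^2)\ell_i\big)X-\big(2\nu\pa_\xi\ell_i+\ell_i(A(\un)-A(\bar u))\big)X_\xi .
\]
Multiply by $qw|X_i|^{q-2}X_i$ and integrate. The integration by parts is justified by regularizing $|X_i|$ near zero. The diffusion gives $q(q-1)\ml D_w(X_i)$ and a term containing $w_\xi$, to which we apply Young's inequality. By \eqref{eq:ubar} and \eqref{eq:negl}, the coefficient of $X$ is $O(|\mu_i|m)+\sn$. For $i=p$ this is $\sn$.

The coefficient of $X_\xi$ is $O(d)$, where $d=|v|+\nu m/\delta$. We have $|X_\xi|\lesssim\sum_l|\pa_\xi X_l|+m|X|$, and $\pa_\xi X_l=0$ almost everywhere on $\{X_l=0\}$. Since $q\le2$, we have $|X_l|^{2-q}|X|^{2q-2}\lesssim|X|^q$. Hence
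\[
\int wd|X_\xi||X|^{q-1}\lesssim\delta\sum_l\ml D_w(X_l)+\int w\Big(\frac{d^2}{\delta\nu}+\nu m^2\Big)|X|^q .
\]
By the definition of $v^\flat$, $d^2/\delta\nu\lesssim(v^\flat)^2/\delta\nu+\sn$. Let $\varphi=w^{1/2}|X_l|^{q/2}$. From $\|\varphi\|_{L^\infty}^2\le\|\varphi\|_{L^2}\|\varphi_\xi\|_{L^2}$ we get
\[
\frac1{\delta\nu}\int(v^\flat)^2\varphi^2\le\delta\nu\|\varphi_\xi\|_{L^2}^2+C_*\nu^{-3}\|v^\flat\|_{L^2}^4\|\varphi\|_{L^2}^2 .
\]
Finally $\nu^{-3}\|v^\flat\|_{L^2}^4\le k$ by \eqref{eq:boot}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Z}]
Apply Lemma~\ref{lem:en} to \eqref{eq:PZ}, with the weight $w_i$ for $Z_i$. We have $|\pa_\xi\log w_p|\lesssim K\fD^{-3}$ and $|\pa_\xi\log w_j|\le m_*$. So $\nu|\pa_\xi\log w_i|^2=\sn$.

For $j\ne p$, we have $\int|\pa_tm_*|\lesssim\tau^{-q}$. Also $m_*\lesssim1$ where $|t|\ge\rho$ or $|\xi|\ge\rho$. By \eqref{eq:sign},
\[
\pa_tw_j+\pa_\xi(\mu_jw_j)\le-cm_*+Cm+Ck .
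\]
By \eqref{eq:mstar}, the resulting term $c\int m_*|Z^\perp|^q$ controls $C_*\int m|Z^\perp|^q$ for any $C_*$, up to $C_*kE_0$. In particular, it reduces the coupling term $\int m|Z||Z^\perp|^{q-1}$ to $\int\sn|Z|^q$. It also supplies the $Z^\perp$ parts of the two integrals on the left of the proposition.

For $t>0$, \eqref{eq:gauge} gives $(\pa_t+\fu\pa_\xi)(t\fD^{-2})\ge\fD^{-2}$. Moreover $t\fD^{-2}(t,0)=t(4t^2+\nu)^{-1/2}$ has derivative $O(k)$. By \eqref{eq:mu} and \eqref{eq:compr}, for all $t$,
\[
\pa_tw_p+\pa_\xi(\mu_pw_p)\le w_p\Big(-(1+K\mathbf 1_{\{t>0\}})\fD^{-2}-c\,\frac{t_+}\nu\mathbf 1_{\{\tau|\xi|\le\nu\}}+\sn\Big).
\]
Apply the elementary inequality
\[
\frac{\tau^2}\nu\int\se\,\varphi^2\lesssim\frac{\tau^2}\nu\int_{\tau|\xi|\le\nu}\varphi^2+\nu\int\varphi_\xi^2
\]
to $\varphi=|Z_p|^{q/2}$, and multiply it by $t_+/\tau^2\le1$. It shows that the good terms for $Z_p$ control $c\int m|Z_p|^q$, using only half of the dissipation.

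The source in \eqref{eq:PZ} is $O((1+\fD^{-1})|v|)-R_t$. For $R_t$ we use \eqref{eq:res} and
\begin{align*}
\nu\varrho|Z|^{q-1}&\le\delta\fD^{-2}|Z|^q+C_*\nu^q\fD^{2q-2}\varrho^q,\\
\nu\fD^{-4}|Z_j|^{q-1}&\le\delta\fD^{-1-q}|Z_j|^q+C_*\nu^q\fD^{(q-2)^2-5}.
\end{align*}
Here $\fD^{-1-q}\le m_*$. The functions multiplying $\nu^q$ have bounded integrals over the support of $R$, and their $\xi$-integrals define $\gamma$.

Sum over $i$. The remaining errors are $C_*kE_0$ and at most $Ce^K\delta$ times the good terms. We absorb the latter by taking $\delta$ small depending on $K$.
\end{proof}

\subsection{Recovery of the error from its flux}
By \eqref{eq:Z}, \eqref{eq:boot} and \eqref{eq:ubar},
\begin{equation}\label{eq:ode}
\nu\pa_\xi v_i=\mu_iv_i+Z_i+R_i+O(\delta\tau|v|).
\end{equation}
Let $\chi_0=\chi(\xi/\rho)$ and
\[
\ml S=\mathbf 1_{\{|\xi|\le2\rho\}}\big(|Z|+\nu\fD^{-1}\big)+\nu|v\,\pa_\xi\chi_0| .
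\]
For $|t|\le\rho$, integrate the equation for $\chi_0v_j$ in its stable direction. By \eqref{eq:sign} and \eqref{eq:res},
\begin{equation}\label{eq:perp}
|\chi_0v^\perp|\lesssim\nu\fD^{-2}+\frac1\nu\int e^{-c_0|\xi-\xi'|/\nu}\big(\ml S+\delta\tau|\chi_0v|\big)(\xi')\,\md\xi' .
\end{equation}

For $t\ge0$ we can recover $v_p$ as well. Introduce
\[
\sigma=\frac1\nu\int_0^\xi\fD,\qquad v^o=\int_\R e^{-|\sigma-\sigma'|/4}\,\frac{\ml S}\fD(\sigma')\,\md\sigma',\qquad
\mathsf a(t)=\tau^{-3}\int_{|\xi|\le2\tau^3}\big(|Z|+\tau v^o\big),
\]
and let $b(t)=v_p(t,0)$. Note that $|\sigma|\ge\tau|\xi|/\nu$. We have $|\pa_\sigma\log w_p|\lesssim K\nu\tau^{-4}$. So there is $t_1=C\sqrt{K\nu}\ge\sqrt\nu$ such that $|\pa_\sigma\log w_p|\le\frac18$ for $t\ge t_1$.

\begin{lemma}\label{lem:rec}
For $t\ge0$,
\begin{gather}
|\chi_0v|\lesssim|b|e^{-|\sigma|/4}+v^o,\label{eq:rec}\\
\frac\nu\tau|b|\lesssim\nu^{\frac{3\theta-1}4}\|\fD v(0)\|_{L^q}+\tau^2\mathsf a+\int_0^t\mathsf a\,\md t',\label{eq:mass}\\
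\|v^o\|_{L^\infty}\lesssim\nu^{\theta-1}\tau^{-\theta}\|\ml S\|_{L^q},\qquad\int w\fD^\kappa(\fD v^o)^q\lesssim\int w\fD^\kappa\ml S^q .\label{eq:vo}
\end{gather}
In the last bound, $\kappa\in\{0,-2\}$, and either $w=1$, or $w=w_p$ and $t\ge t_1$. Moreover,
\begin{equation}\label{eq:a}
\mathsf a\lesssim\tau^{-3/q}\|\ml S\|_{L^q},\qquad\tau\mathsf a^q\lesssim\int\fD^{-2}\ml S^q .
\end{equation}
\end{lemma}

\begin{proof}
Since $|\pa_\sigma\fD^4|\lesssim\nu$, we have $\fD^4(\sigma)\lesssim(1+|\sigma-\sigma'|)\fD^4(\sigma')$. So \eqref{eq:vo} follows from H\"older's inequality and Fubini's theorem. Then \eqref{eq:a} follows from H\"older's inequality, since $\fD\asymp\tau$ for $|\xi|\le2\tau^3$.

Integrate the equation for $\chi_0v_p$ outward from $\xi=0$. By \eqref{eq:sign} and $\int\tau\se\lesssim\nu$, the propagator is $O(e^{-|\sigma-\sigma'|/3})$. With $*$ denoting convolution in $\sigma$, we get for $|\xi|\le2\rho$
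\begin{equation}\label{eq:duh}
\Big|\chi_0v_p-b\exp\Big(\frac1\nu\int_0^\xi\mu_p\Big)\Big|+|\chi_0v^\perp|\lesssim e^{-|\cdot|/3}*\big(\ml S/\fD+\delta|\chi_0v|\big).
\end{equation}
For $v^\perp$ we used \eqref{eq:perp}, $c_0\ge\fD$, and $\ml S/\fD\ge\nu\fD^{-2}$. Since $e^{-|\cdot|/3}*e^{-|\cdot|/4}\lesssim e^{-|\cdot|/4}$ and $\delta$ is small, iterating \eqref{eq:duh} gives \eqref{eq:rec}. It also bounds the right side of \eqref{eq:duh} by $C(\delta|b|e^{-|\sigma|/4}+v^o)$.

Consider the mass $\ml M=\int\chi(\xi/\tau^3)\,\ell v$. On the support of the cutoff, $\chi_0=1$ and $\ell v=v_p+O(\delta|v|)$. The exponential in \eqref{eq:duh} is positive, and it is bounded below for $|\xi|\le\nu/\tau\le\tau^3$. Therefore
\[
\frac\nu\tau|b|\lesssim|\ml M|+\tau^2\mathsf a .
\]
From $v_t=Z_\xi$ and \eqref{eq:rec},
\[
|\dot{\ml M}|\lesssim\mathsf a+\tau^{-2}\int_{\tau^3\le|\xi|\le2\tau^3}|v|\lesssim\mathsf a+\tau^{-2}e^{-\tau^4/4\nu}\,\frac\nu\tau|b|\lesssim\mathsf a+k|\ml M| .
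\]
H\"older's inequality gives $|\ml M(0)|\lesssim\nu^{(3\theta-1)/4}\|\fD v(0)\|_{L^q}$. Now \eqref{eq:mass} follows from Gr\"onwall's inequality.
\end{proof}

\section{\texorpdfstring{Approximation of $\un$}{Approximation of the Viscous Solution}}
We now close the estimates, first for $t\le0$ in Section~7.1 and then for $t\ge0$ in Section~7.2. The proof of Theorem~\ref{thm} comes at the end. It rests on the following result.

\begin{prop}\label{prop:v}
For small $\be$ and $\nu$, the solution $\un$ exists on $[\tin,\be]$, and there is $v^\sharp\ge0$ such that
\begin{equation}\label{eq:v}
|v|\le v^\sharp+C_*t_+^{3\theta/2}\se^2,\qquad\|v^\sharp\|_{L^\infty}\le C_*\Big(\frac\nu\tau\Big)^\theta,\qquad\|\min\{\fD,1\}v^\sharp\|_{L^q}\le C_*\nu .
\end{equation}
\end{prop}

\subsection{Approximation at shock formation}
\begin{lemma}\label{lem:neg}
Assume \eqref{eq:boot}. For $t\le0$ we have $\|Z\|_{L^q}+\|\fD v\|_{L^q}\le C_*\nu$, and \eqref{eq:v} holds with $v^\sharp=|v|$.
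\end{lemma}

\begin{proof}
Here $m=\fD^{-2}$ and $w_p=1$. Apply Lemma~\ref{lem:en} to \eqref{eq:Pv} with $w=\fD^q$, and let $E_1=\sum_i\int\fD^q|v_i|^q$. By \eqref{eq:gauge},
\[
(\pa_t+\fu\pa_\xi)\log\fD=-\frac{\fd^2}{2\fD^4}=-\frac m2+O(k).
\]
Hence \eqref{eq:mu} and \eqref{eq:compr} give
\[
w_t+(\mu_pw)_\xi\le\Big(-\Big(1+\frac q2\Big)m+\sn\Big)w .
\]
By \eqref{eq:app2} and \eqref{eq:alg}, the $p$-component of the source is
\[
mv_p+O(m|v^\perp|)+\sn|v|-\ell_p(\bar u)R_\xi .
\]
The total coefficient of $mw|v_p|^q$ is thus $q-1-\frac q2$, which is negative.

For $j\ne p$ we use only $|w_t+(\mu_jw)_\xi|\lesssim(\fD^{-3}+1)w$. The coupling terms are treated by Young's inequality and $C_*m\le\fD^{-3}+C_*$. By \eqref{eq:resx}, the residual contributes at most a constant times
\[
\int_{\operatorname{supp}R}\Big(\delta m|\fD v|^q+C_*\nu^q\fD^{-2-q}+\fD^{q-3}|v^\perp|^q+\nu^q\fD^{-3-q}\Big).
\]
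Summing over the components,
\[
\dot E_1+c\int m|\fD v|^q\le C\int\fD^{q-3}|v^\perp|^q+C_*k(E_1+\nu^q).
\]
Where $|t|\ge\rho$ or $|\xi|\ge\rho$ we have $\fD\gtrsim1$. Elsewhere we use \eqref{eq:perp}. This gives
\[
\int\fD^{q-3}|v^\perp|^q\lesssim\int\fD^{q-1}m\big(|Z|^q+|\fD v|^q\big)+E_1+\nu^q\tau^{-q}.
\]
Since $\fD^{q-1}m=\sn$,
\[
\dot E_1+c\int m|\fD v|^q\le C\delta\int m|Z|^q+C_*k(E_0+E_1+\nu^q).
\]
On the other hand, $\fD^{-1}|v|=m|\fD v|$ and $|v|\lesssim k|\fD v|$. So Proposition~\ref{prop:Z} gives
\[
\dot E_0+c\int m|Z|^q\le C\int m|\fD v|^q+C_*k(E_0+E_1)+C_*\nu^q\gamma .
\]
Add a large multiple of the former inequality to the latter, and take $\delta$ small. Gr\"onwall's inequality yields $E_0+E_1\le C_*\nu^q$.

It remains to bound $v$ pointwise. We have $\|v\|_{L^q}\le C_*\nu/\tau$, and \eqref{eq:ode} gives $\|\pa_\xi v_p\|_{L^q}\le C_*$. The inequality
\begin{equation}\label{eq:sob}
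\|G\|_{L^\infty}\lesssim\|G\|_{L^q}^\theta\|G_\xi\|_{L^q}^{1-\theta},
\end{equation}
valid on lines and half-lines, gives $|v_p|\le C_*(\nu/\tau)^\theta$. The same argument applies to $v^\perp$ where $t\le-\rho$ or $|\xi|\ge\rho$. Elsewhere \eqref{eq:perp} and H\"older's inequality give $|v^\perp|\le C_*(\nu^{1/2}+\nu^\theta)$.
\end{proof}

\subsection{Approximation in shock development}
\begin{lemma}\label{lem:pos}
Assume \eqref{eq:boot} with $T>0$. If $K$ is large, then \eqref{eq:v} holds on $[0,T]$.
\end{lemma}

\begin{proof}
Let
\[
E_2=\sum_i\int\big(1-\chi(2\xi/\rho)\big)^2|v_i|^q,\qquad\ml E(t)=\nu^q+\sup_{[0,t]}(E_0+E_2).
\]
Then $\|\ml S\|_{L^q}^q\lesssim\ml E$, and $\ml E(0)\le C_*\nu^q$ by Lemma~\ref{lem:neg}. Note that $2-\frac3q=3\theta-1>0$. So \eqref{eq:mass} and \eqref{eq:a} give
\begin{equation}\label{eq:b}
|b|\le C_*\tau^{3\theta}\nu^{-1}\ml E^{1/q}.
\end{equation}

\emph{Away from the shock.} By \eqref{eq:rec}, \eqref{eq:vo} and \eqref{eq:b}, $\int_{|\xi|\ge\rho/2}|v|^q\le C_*\ml E$. In this region $m\lesssim1$ and $|R_\xi|\lesssim\nu$. Lemma~\ref{lem:en}, applied to \eqref{eq:Pv}, gives
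\begin{equation}\label{eq:E2}
\dot E_2\le C_*k\ml E .
\end{equation}

\emph{The critical term.} Let
\[
\ml I=C\int w_p(1+\fD^{-1})|v||Z|^{q-1},\qquad\ml H=\int w_p\fD^{-2}|Z|^q,
\]
so that $\ml I$ is the first term on the right in Proposition~\ref{prop:Z}. We must bound the time integral of $\ml I$ by that of $\ml H$ with a constant independent of $K$, up to harmless terms. Observe that
\begin{equation}\label{eq:SH}
\int w_p\fD^{-2}\ml S^q\le C\ml H+C_*k\ml E .
\end{equation}

The region $|\xi|\ge\rho$ contributes at most $C_*\ml E$ to $\ml I$. For $t\le t_1$ we have $\tau\le C_*\nu^{1/4}$. Then \eqref{eq:rec}, \eqref{eq:vo} and \eqref{eq:b} give $\|\fD\chi_0v\|_{L^q}^q\le C_*\ml E$. Hence $\ml I\le C_*\nu^{-1/2}\ml E\le C_*k\ml E$ for these times.

Let $t\ge t_1$, and insert \eqref{eq:rec} on $|\xi|\le\rho$. By \eqref{eq:vo} and \eqref{eq:SH}, the term $v^o$ contributes at most
\[
C\int w_p\fD^{-2}\big((\fD v^o)^q+|Z|^q\big)\le C\ml H+C_*k\ml E .
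\]
For the other term, put $\mathsf b=\nu\tau^{-3}|b|$. Since $w_p(t,0)=1$, we have $w_p\le e^{|\sigma|/8}$. So
\[
w_p\fD^{-1}|b|e^{-|\sigma|/4}\le\mathsf b\,\frac{\tau^2}\nu\se,\qquad\frac{\tau^2}\nu\se\lesssim m,\qquad\int\frac{\tau^2}\nu\se\lesssim\tau .
\]
By Young's inequality, this term contributes at most $c\int m|Z|^q+C\tau\mathsf b^q$, with $c$ as in Proposition~\ref{prop:Z}.

We have $\tau^2\asymp t+\sqrt\nu$ and $\frac12<q-1$. The weighted Hardy inequality therefore gives
\[
\int_0^t\tau\Big(\tau^{-2}\int_0^{t'}\mathsf a\Big)^q\md t'\lesssim\int_0^t\tau\mathsf a^q\,\md t' .
\]
Also $\int_0^t\tau^{1-2q}\,\md t'\lesssim\nu^{(3-2q)/4}$, and $q(3\theta-1)=2q-3$. From \eqref{eq:mass}, Lemma~\ref{lem:neg}, \eqref{eq:a} and \eqref{eq:SH} we obtain
\[
\int_0^t\tau\mathsf b^q\,\md t'\le C\int_0^t\ml H\,\md t'+C_*\int_0^tk\ml E\,\md t'+C_*\nu^q .
\]

\emph{Conclusion.} Integrating Proposition~\ref{prop:Z} and \eqref{eq:E2}, we find
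\[
(E_0+E_2)(t)+(cK-C)\int_0^t\ml H\,\md t'\le C_*\nu^q+C_*\int_0^tk\ml E\,\md t' .
\]
The constants $c$ and $C$ do not depend on $K$ or $\delta$. We fix $K\ge C/c$. Gr\"onwall's inequality then gives $\ml E\le C_*\nu^q$.

Hence $|b|\le C_*\tau^{3\theta}$. By \eqref{eq:vo}, $v^o$ satisfies the bounds required of $v^\sharp$. So does $|v|$ on $|\xi|\ge\rho$, by \eqref{eq:ode} and \eqref{eq:sob}. For $t\le\sqrt\nu$, the term $|b|e^{-|\sigma|/4}$ satisfies them too. For $t\ge\sqrt\nu$ that term is at most $C_*t^{3\theta/2}\se^2$. In view of \eqref{eq:rec}, this proves \eqref{eq:v}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:v}]
The semilinear problem \eqref{eq:visc} has a smooth solution as long as its values stay in a compact subset of $\ml U$. For small $\delta$ this is ensured by \eqref{eq:boot}. The inequalities in \eqref{eq:boot} are strict at $t=\tin$. On any interval where they hold, Lemmas~\ref{lem:neg} and~\ref{lem:pos} give \eqref{eq:v}, with $C_*$ independent of $\be$ and $\nu$.

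Choose $\be$ so that $C_*\be^{(3\theta-1)/2}\le\delta/4$. Since $(\nu/\tau)^\theta\le\nu^{(3\theta-1)/4}\tau$, we get $|v|\le\delta\tau/2$ for small $\nu$. Moreover $v^\flat\le v^\sharp$. Since $\theta>\frac38$, for small $\nu$ we have
\[
\|v^\flat\|_{L^2}^2\le\|v^\sharp\|_{L^\infty}^{2-q}\|v^\sharp\|_{L^q}^q\le C_*(\nu/\tau)^{1+2\theta}\le\tfrac12\nu^{7/4}\tau^{-2}.
\]
Both bounds in \eqref{eq:boot} are strictly improved. By continuity, the solution exists and satisfies \eqref{eq:v} up to $t=\be$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm}]
All parameters are now fixed. Write
\begin{equation}\label{eq:split}
\un-\uz-\fw r=v+(\ua-\uz-\fw r).
\end{equation}
Part (ii) follows from \eqref{eq:v} and \eqref{eq:app1}, because $\nu\fD^{-2}\le\nu^{1/2}$ and $\se^2\le e^{-\sqrt{t_+}|\xi|/4\nu}$.

Lemma~\ref{lem:P} gives, both inside and outside $\Oin$,
\begin{equation}\label{eq:w}
\fw=\nu\,\pa_\xi\log\fD^2+O\big(\nu^2\fD^{-7}+\iota\sqrt t\,e^{-|Y|/2}\big).
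\end{equation}
Thus $|\fw|\lesssim\nu\fD^{-3}+\sqrt{t_+}\,\se^2$, and (i) follows from (ii).

For (iii), note that $\fD^{-1}\lesssim|\xi|^{-1/3}$, which is locally in $L^{q/(q-1)}$. By \eqref{eq:v}, \eqref{eq:app1} and H\"older's inequality, the right side of \eqref{eq:split} is $O(\nu)$ in $L^1(-\xi_1,\xi_1)$. So is the remainder in \eqref{eq:w}. Finally, $\fD$ is even in $\xi$ and increasing in $|\xi|$, and $\fD^4(t,0)\asymp t^2+\nu$. Therefore
\[
\int_{-\xi_1}^{\xi_1}|\pa_\xi\log\fD^2|\,\md\xi=\log\frac{\fD^4(t,\xi_1)}{\fD^4(t,0)}=\log\frac1{t^2+\nu}+O(1),
\]
which proves (iii).
\end{proof}

\begin{thebibliography}{99}
\bibitem{ACG1} J. Anderson, S. Chaturvedi and C. Graham, \emph{Shock formation in 1D conservation laws I: Inviscid structure}, arXiv:2506.17148.
\bibitem{ACG2} J. Anderson, S. Chaturvedi and C. Graham, \emph{Shock formation in 1D conservation laws II: Vanishing viscosity}, arXiv:2506.17156.
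\bibitem{BB} S. Bianchini and A. Bressan, \emph{Vanishing viscosity solutions of nonlinear hyperbolic systems}, Ann. of Math. 161 (2005), 223--342.
\bibitem{BCS} A. Bressan, L. Caravenna and W. Shen, \emph{Local asymptotic patterns for viscous approximations of conservation laws}, arXiv:2605.00189.
\bibitem{BY} A. Bressan and T. Yang, \emph{On the convergence rate of vanishing viscosity approximations}, Comm. Pure Appl. Math. 57 (2004), 1075--1109.
\bibitem{BDSV} T. Buckmaster, T. D. Drivas, S. Shkoller and V. Vicol, \emph{Simultaneous development of shocks and cusps for 2D Euler with azimuthal symmetry from smooth data}, Ann. PDE 8 (2022).
\bibitem{CG} S. Chaturvedi and C. Graham, \emph{The inviscid limit of viscous Burgers at nondegenerate shock formation}, Ann. PDE 9 (2023); arXiv:2204.01170.
\bibitem{DY} M. Ding and H. Yin, \emph{Formation and construction of a shock wave for one dimensional $n\times n$ strictly hyperbolic conservation laws with small smooth initial data}, arXiv:2212.05460.
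\bibitem{DE} B. Dubrovin and M. Elaeva, \emph{On critical behavior in nonlinear evolutionary PDEs with small viscosity}, arXiv:1301.7216.
\bibitem{Go} J. Goodman, \emph{Nonlinear asymptotic stability of viscous shock profiles for conservation laws}, Arch. Ration. Mech. Anal. 95 (1986), 325--344.
\bibitem{GX} J. Goodman and Z. Xin, \emph{Viscous limits for piecewise smooth solutions to systems of conservation laws}, Arch. Ration. Mech. Anal. 121 (1992), 235--265.
\bibitem{Il} A. M. Il'in, \emph{Matching of Asymptotic Expansions of Solutions of Boundary Value Problems}, Transl. Math. Monogr. 102, Amer. Math. Soc., 1992.
\bibitem{La} P. D. Lax, \emph{Hyperbolic systems of conservation laws II}, Comm. Pure Appl. Math. 10 (1957), 537--566.
\bibitem{Le} M.-P. Lebaud, \emph{Description de la formation d'un choc dans le $p$-syst\`eme}, J. Math. Pures Appl. 73 (1994), 523--565.
\bibitem{MP} A. Majda and R. L. Pego, \emph{Stable viscosity matrices for systems of conservation laws}, J. Differential Equations 56 (1985), 229--262.
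\bibitem{Ro} F. Rousset, \emph{Viscous approximation of strong shocks of systems of conservation laws}, SIAM J. Math. Anal. 35 (2003), 492--519.
\bibitem{TT} T. Tang and Z.-H. Teng, \emph{Viscosity methods for piecewise smooth solutions to scalar conservation laws}, Math. Comp. 66 (1997), 495--526.
\bibitem{WYZ} C. Wang, Y. Yang and Z. Zhang, \emph{The inviscid limit of viscous Burgers through shock formation and development}, arXiv:2610.16420.
\bibitem{W} W.-C. Wang, \emph{On $L^1$ convergence rate of viscous and numerical approximate solutions of genuinely nonlinear scalar conservation laws}, SIAM J. Math. Anal. 30 (1998), 38--52.
\bibitem{YZ} H. Yin and W. Zhu, \emph{Formation and construction of large variational shock waves for 1-D $n\times n$ quasilinear hyperbolic conservation systems}, arXiv:2506.19313.
\bibitem{Yu} S.-H. Yu, \emph{Zero-dissipation limit of solutions with shocks for systems of hyperbolic conservation laws}, Arch. Ration. Mech. Anal. 146 (1999), 275--370.
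\end{thebibliography}

\end{document}
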